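# Calderón–Zygmund estimates for the fast diffusion and porous medium equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nonnegative weak solutions of $u_t-\operatorname{div}(A\nabla u^m)=\operatorname{div}F$, where $A$ has small mean oscillation. We prove that $F\in L^s$ implies $\nabla u^m\in L^s_{\rm loc}$ for every $s\in(2,\infty)$ in the whole fast diffusion range $\frac{(n-2)_+}{n+2}<m<1$. The lower bound on $m$ is optimal. For $m>1$ we obtain every $s$ when $(n-1)(m-1)^2\le1$, and in general all $s$ below an explicit number $s_m>4$. The exponent $4$ is the largest that works for all $m$. One ingredient is a new Lipschitz estimate for the homogeneous fast diffusion equation.

## 1. Introduction

Let $m>0$, $m\neq1$, and consider nonnegative solutions of
$$u_t-\operatorname{div}\big(A(x,t)\nabla u^m\big)=\operatorname{div}F,\tag{1.1}$$
where $A$ is measurable and symmetric, with $\Lambda^{-1}I\le A\le\Lambda I$. The Calderón–Zygmund problem asks whether $\nabla u^m$ is as integrable as $F$. Put
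$$m_s=\frac{(n-2)_+}{n+2},\qquad m_c=\frac{(n-2)_+}{n}.$$

### Previous results

For the parabolic $p$-Laplacian, Kinnunen and Lewis [KL] proved a small gain of gradient integrability. Acerbi and Mingione [AM] then obtained the full Calderón–Zygmund theory; see [ABDM] for recent work.

For (1.1), to our knowledge, only the first step has been taken. Gianazza and Schwarzacher [GS1, GS2] proved higher integrability for nonnegative solutions. Bögelein, Duzaar, Korte and Scheven [BDKS] for $m>1$, and Bögelein, Duzaar and Scheven [BDS] for $m_s<m<1$, proved
$$F\in L^{2+\epsilon}_{\rm loc}\ \Longrightarrow\ \nabla u^m\in L^{2+\epsilon}_{\rm loc}\qquad\text{for small }\epsilon>0 .$$
These last results allow systems and measurable coefficients.

For the homogeneous equation $u_t=\Delta u^m$, the following is known.

- $\nabla u^m$ is locally bounded for $m_c<m<1$ [DKV, BDGLS] and for $\frac{n-1}{n+3}<m<1$ [X].
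- Bénilan's version of Bernstein's method gives gradient bounds when $(n-1)(m-1)^2\le1$; see [DS], and [HXZ] for local estimates.
- For every $m$, Sun and Yang [SY] bound $\nabla u^\beta$ for some sufficiently large $\beta$.
- For slow diffusion there are $L^4$ bounds on the pressure gradient [AB, DP].

For $3\le n\le9$, none of the ranges in the first two items reaches $m_s$.

### Results

A *box* is a set $Q=K_\rho(x_0)\times(t_0-\tau,t_0+\tau)$, where $K_\rho(x_0)=x_0+(-\rho,\rho)^n$. The box $aQ$ has the same centre and half-sides $a\rho,a\tau$. We write $Q_a=(-a,a)^{n+1}$, and $\langle f\rangle_E$ for the mean of $f$ over $E$. Taking suprema over boxes $Q\subset Q_4$, set
$$[A]=\sup_Q\big\langle|A-\langle A\rangle_Q|\big\rangle_Q,\qquad [A]_x=\sup_Q\big\langle|A-\langle A(\cdot,t)\rangle_{K_\rho(x_0)}|\big\rangle_Q .$$

Throughout, we use the notation
$$v=u^m,\quad q=\frac1m,\quad\gamma=q-1,\quad p=\max\{2,q+1\}=2+\gamma_+,\quad
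\kappa=\begin{cases}2-\frac{n\gamma}{q+1},&m<1,\\ q+1,&m>1.\end{cases}$$
Note that $\kappa>0$ exactly when $m>m_s$. A *weak solution* is a distributional solution of (1.1) with $v\in L^p_{\rm loc}$ and $\nabla v\in L^2_{\rm loc}$. Solutions are nonnegative unless stated otherwise.

**Theorem 1 (fast diffusion).** *Let $m_s<m<1$ and $2<s<\infty$. There are $\delta,C>0$, depending only on $n,m,\Lambda,s$, such that if $[A]\le\delta$, every weak solution of (1.1) in $Q_4$ satisfies*
$$\|\nabla u^m\|_{L^s(Q_1)}\le C\Big(1+\int_{Q_4}u^{mp}\Big)^{1/\kappa}+C\|F\|_{L^s(Q_4)}.\tag{1.2}$$
*If $m_c<m<1$, it suffices that $[A]_x\le\delta$, so $A$ may be merely measurable in time.*

For $m>1$ let $s_m$ be the unique root in $(4,\infty)$ of
$$(m-1)(s-1)(s-4)^2=2(s-2)^2 .$$

**Theorem 2 (slow diffusion).** *Let $m>1$ and $2<s<\infty$. Suppose that either $(n-1)(m-1)^2\le1$ or $s<s_m$. Then (1.2) holds whenever $[A]\le\delta$, with $\delta,C$ depending only on $n,m,\Lambda,s$.*

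The first alternative includes $n=1$ with any $m$, and the Boussinesq case $n=m=2$.

The scaling $v\mapsto h^{-1}v(x_0+\rho x,t_0+h^\gamma\rho^2t)$ transfers (1.2) to every box. In particular, in the ranges above and for continuous $A$,
$$F\in L^s_{\rm loc}\ \Longrightarrow\ \nabla u^m\in L^s_{\rm loc}.\tag{1.3}$$

**Theorem 3 (homogeneous equation).** *Let $m_s<m<1$, and let $0\le u\le1$ solve $u_t=\Delta u^m$ in $Q_2$. Then for every $\theta>0$ we have $|\nabla u^\theta|\le C(n,m,\theta)$ in $Q_1$.*

**Theorem 4 (sharpness).** *Take $A=I$ and $F=0$.*

1. *If $n\ge3$ and $m<m_s$, then (1.3) fails for large $s$. If $m=m_s$ and $s>2$, then $\|\nabla u^m\|_{L^s(Q_1)}$ cannot be bounded in terms of $\int_{Q_4}u^{m+1}$.*
2. *If $n\ge2$ and $s>4$, then (1.3) fails for all large $m$.*
3. *If $n=2$ and $m>0$ is small, then (1.3) fails, for large $s$, for a bounded sign-changing solution, with $u^m:=|u|^{m-1}u$.*

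For fixed $m>1+(n-1)^{-1/2}$ we do not determine the exact range of $s$. Proposition 5 reduces that question, up to the endpoint, to the homogeneous equation.

### Method

Phan [P] proves Calderón–Zygmund estimates for linear equations whose diffusion degenerates like a Muckenhoupt weight $\beta(x)$, while the time derivative carries no weight. He uses cylinders whose height is $\rho^2$ times a mean of $1/\beta$. On these he proves, by compactness, a Poincaré inequality for solutions and an approximation by frozen equations. He concludes with the level-set method of Caffarelli and Peral [CP].

Equation (1.1) has the same imbalance, with $\beta=mu^{m-1}$, and we follow the same scheme. Here the weight depends on time and on the solution, and it need not be a Muckenhoupt weight. We therefore keep the degeneracy in the frozen equation and construct the cylinders recursively, as a tree. Cylinders adapted to the size of the solution go back to DiBenedetto and Friedman [DF], and were used for gradient estimates in [GS1].

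## 2. Known facts

For $\varepsilon\in[0,1]$ and $1+\varepsilon w\ge0$ define
$$b_\varepsilon(w)=q\int_0^w(1+\varepsilon y)^\gamma dy,\qquad\Psi_\varepsilon(w)=q\int_0^wy(1+\varepsilon y)^\gamma dy,\qquad\Phi_\varepsilon(w)=w^2+\varepsilon^{p-2}|w|^p,$$
with $0^0=1$. These functions are jointly continuous, and $(1+\varepsilon w)^q=1+\varepsilon b_\varepsilon(w)$. Uniformly in $\varepsilon$,
$$\Psi_\varepsilon(w)\asymp w^2(1+\varepsilon|w|)^\gamma,\qquad\Psi_\varepsilon+|b_\varepsilon|\le C(1+\Phi_\varepsilon).\tag{2.1}$$

**(F1) Chain rule** [AL]. Suppose $\partial_tb_\varepsilon(w)=\operatorname{div}G$, with $G,\nabla w\in L^2_{\rm loc}$ and $\Phi_\varepsilon(w)\in L^1_{\rm loc}$. Then
$$\partial_t\Psi_\varepsilon(w)=\operatorname{div}(wG)-G\cdot\nabla w$$
in distributions. The same holds with $v,\ v^q,\ \frac q{q+1}v^{q+1}$ in place of $w,\ b_\varepsilon(w),\ \Psi_\varepsilon(w)$. In particular $v\in C_tL^{q+1}_{\rm loc}$, so our notion of solution is the usual one.

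The next three facts concern the *frozen equation*
$$\partial_tv^q=\operatorname{div}(\bar A(t)\nabla v),\tag{2.2}$$
with $\bar A$ measurable, symmetric and uniformly elliptic, and $m>m_s$. Constants depend on $\bar A$ only through its ellipticity.

**(F2) Boundedness and continuity** [DF, DGV, BDGLS]. Away from the parabolic boundary, the supremum and a Hölder norm of $v$ are bounded in terms of $\|v\|_{L^p}$. For $m<1$ and $\mu=2(q+1)-n\gamma>0$, [BDGLS, Theorem 1.5] gives
$$\sup_{K_{\rho/2}\times(-\tau/2,0]}v\le C\Big(\frac{\rho^2}\tau\Big)^{n/\mu}\langle v^{q+1}\rangle_{K_\rho\times(-\tau,0]}^{2/\mu}+C\Big(\frac\tau{\rho^2}\Big)^{1/\gamma}.\tag{2.3}$$

**(F3) Nondegenerate solutions.** If $0<c\le v\le1/c$ in a cylinder, then $|\nabla v|\le C\|v-1\|_{L^2}$ away from its parabolic boundary. Indeed, $v^q-1$ solves a linear divergence form equation with matrix $q^{-1}v^{-\gamma}\bar A(t)$. By (F2) this matrix is Hölder continuous in $x$, so the Schauder estimate for coefficients measurable in time [L] applies.

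**(F4) Positivity.** Let $m<1$. If $v$ vanishes at $(x_0,t_0)$, then $v(\cdot,t_0)\equiv0$ on the connected spatial domain. This follows from continuity and the expansion of positivity [BDGLS, Proposition 1.8], applied with a small level just before $t_0$.

If $m_c<m<1$, the following Harnack inequality holds [BDGLS, Theorem 1.10]. Suppose $v\le1$ in $Q_2$, $z_0\in Q_1$ and $v_0=v(z_0)>0$. Then $cv_0\le v\le v_0/c$ on the box centred at $z_0$ with half-sides $c$ and $cv_0^\gamma$.

**(F5) The Dirichlet problem** [BH, A, BF]. Let $m_s<m<1$, let $\Omega$ be smooth and bounded, and let $0\le z_0\in H^1_0\cap L^\infty(\Omega)$. The equation $\partial_tz^q=\Delta z$ has an energy solution with initial value $z_0$ and zero lateral values. The functions $H=\int z^{q+1}$ and $D=\int|\nabla z|^2$ satisfy $\frac q{q+1}H'=-D$, and $D/H^{2/(q+1)}$ is nonincreasing while $H>0$. By comparison, $z$ stays below any bounded nonnegative weak solution that is initially above $z_0$.

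**(F6) Approximation** [DK, V]. For $m>1$, a weak solution $0\le u\le1$ of $u_t=\Delta u^m$ is, on compactly contained cylinders, a pointwise limit of smooth solutions with values in $(0,2]$.

## 3. From the frozen equation to the full equation

In this section $m>m_s$. We treat two ways of freezing at once.

- In *full freezing*, $\bar A$ is constant and $\operatorname{osc}A=[A]$.
- In *partial freezing*, $\bar A=\bar A(t)$ and $\operatorname{osc}A=[A]_x$.

For $2<r<\infty$ consider the following property of the chosen class of matrices $\bar A$.

> $(H_r)$ For boxes $Q'\Subset Q$, all solutions $0\le v\le M$ of (2.2) in $Q$ satisfy $\|\nabla v\|_{L^r(Q')}\le C$, where $C$ depends only on $n,m,r,M,Q,Q'$ and the ellipticity.

**Proposition 5.** *Assume $(H_r)$ and let $2<s<r$. Then there is $\delta>0$ such that (1.2) holds whenever $\operatorname{osc}A\le\delta$.*

### 3.1 Admissible boxes

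Let $\lambda>0$. A box $Q$ with half-sides $\rho,\tau$ and $4Q\subset Q_4$ is *$\lambda$-admissible* if there is a *height* $h\ge\lambda\rho$ such that
$$h^\gamma\rho^2\le\tau\le2h^\gamma\rho^2\tag{3.1}$$
and
$$\mathcal E(Q,h):=\big\langle|v-h|^2+h^{2-p}|v-h|^p\big\rangle_{4Q}\le4(\lambda\rho)^2.\tag{3.2}$$
Thus $h$ measures the size of $v$, and $\lambda$ bounds its slope at scale $\rho$.

A *subdivision* of $Q$ is a partition, up to a null set, into congruent boxes $P$ with half-sides $\rho'\le\rho/4$ and $\tau'\le\tau/4$. Then $4P\subset2Q$.

We use the following remark twice. If $t_*\le\tau/8$, cutting the time interval into $\lfloor\tau/t_*\rfloor$ equal parts gives $t_*\le\tau'\le\min\{2t_*,\tau/8\}$.

**Lemma 6.** *There is $C_1=C_1(n,m)\ge1$ with the following property. Suppose that $Q$ and $h$ satisfy (3.1), and that $\langle v^p\rangle_{4Q}\le Eh^p$ with $E\ge1$. Then for every $\lambda\ge(C_1E)^{1/\kappa}h/\rho$, the box $Q$ has a subdivision into $\lambda$-admissible boxes.*

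*Proof.* By scaling, let $h=\rho=1$, so that $\lambda\ge1$ and $1\le\tau\le2$. Put
$$N=\lceil8\lambda^{\gamma_+/(q+1)}\rceil,\qquad\rho'=1/N,\qquad h'=\lambda/N .$$
Then $t_*:=h'^\gamma\rho'^2=\lambda^\gamma N^{-q-1}\le1/8$. Cut time as in the remark. Each resulting box $P$ satisfies (3.1) with height $h'$, and $|Q|/|P|\le2N^n/t_*$. Hence
$$h'^{-p}\langle v^p\rangle_{4P}\le2EN^{n+q+1+p}\lambda^{-\gamma-p}\le C_1E\lambda^{-\kappa}\le1 .$$
Since $|v-h'|\le\max\{v,h'\}$, we obtain $\mathcal E(P,h')\le4h'^2=4(\lambda\rho')^2$. ∎

**Lemma 7.** *There is $L=L(n,m)\ge2$ such that every $\lambda$-admissible box has a subdivision into $L\lambda$-admissible boxes.*

*Proof.* Fix an integer $N\ge\max\{4,(3^pC_1)^{1/\kappa}\}$ and put $L=N^{(n+4)/2}$. Admissibility gives $\langle v^p\rangle_{4Q}\le3^ph^p$. If $L\lambda\ge Nh/\rho$, apply Lemma 6.

Otherwise take $\rho'=\rho/N$, $\tau'=\tau/N^2$, and keep the height $h$. Then $L\lambda\rho'\le h$ and
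$$\mathcal E(P,h)\le N^{n+2}\mathcal E(Q,h)\le4(L\lambda\rho')^2.\qquad∎$$

### 3.2 Compactness

On a $\lambda$-admissible box define $w$ by
$$v(x_0+\rho x,t_0+\tau t)=h+\lambda\rho\,w(x,t),$$
and put $\varepsilon=\lambda\rho/h\in(0,1]$ and $\theta=\tau/(h^\gamma\rho^2)\in[1,2]$. Then
$$\partial_tb_\varepsilon(w)=\operatorname{div}(\tilde A\nabla w+\tilde F)\quad\text{in }Q_4,\qquad\langle\Phi_\varepsilon(w)\rangle_{Q_4}\le4,\tag{3.3}$$
where $\tilde A=\theta A$ and $\tilde F=\theta F/\lambda$ in the new variables. The limiting value $\varepsilon=0$ corresponds to a linear equation.

**Lemma 8.** *Let $(w_k,\varepsilon_k,A_k,F_k)$ satisfy (3.3), with $\Lambda^{-1}I\le A_k\le2\Lambda I$ and $F_k$ bounded in $L^2(Q_4)$. Along a subsequence, $\varepsilon_k\to\varepsilon\in[0,1]$ and:*

- *$w_k\to w$ a.e. and in $L^2_{\rm loc}$, and $\nabla w_k\rightharpoonup\nabla w$ in $L^2_{\rm loc}$;*
- *$\Phi_{\varepsilon_k}(w_k)$ is locally uniformly integrable, and $\langle\Phi_\varepsilon(w)\rangle_{Q_4}\le4$;*
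- *$b_{\varepsilon_k}(w_k)\to b_\varepsilon(w)$ and $\Psi_{\varepsilon_k}(w_k)\to\Psi_\varepsilon(w)$ in $L^1_{\rm loc}$.*

*Proof.* We drop the index $k$ and work on an arbitrary box compactly contained in $Q_4$. By (F1) with a cutoff, and (2.1),
$$\sup_t\int\Psi_\varepsilon(w)\,dx+\iint|\nabla w|^2\le C.\tag{3.4}$$

Since $m>m_s$, there is a finite $2^*>p$ with $H^1_{\rm loc}\subset L^{2^*}_{\rm loc}$. Put $l=2^*/(2^*-2)$, so that $l\gamma_+<q+1$. Choose $\iota>0$ with $l(\gamma_++\iota)\le q+1$. By (2.1), the function $g=|w|^\iota(1+\varepsilon|w|)^{\gamma_+}$ satisfies $g^l\le C(1+\Psi_\varepsilon(w))$. Therefore
$$\iint|w|^\iota\Phi_\varepsilon(w)\le2\iint w^2g\le2\int\|w(t)\|_{2^*}^2\|g(t)\|_l\,dt\le C .$$
As $\Phi_\varepsilon(w)\le w^2+|w|^p$, this proves uniform integrability. It also bounds $w$ in $L^{2+\iota}$.

Write $w^\sigma=w(\cdot,\cdot+\sigma)$. Integrate (3.3) over $(t,t+\sigma)$, test with $(w^\sigma-w)\zeta^2$ for a cutoff $\zeta$, and integrate in $t$. By (3.4),
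$$\iint\big(b_\varepsilon(w^\sigma)-b_\varepsilon(w)\big)(w^\sigma-w)\zeta^2\le C\sigma .$$
By continuity and strict monotonicity, $(b_\varepsilon(y)-b_\varepsilon(y'))(y-y')\ge c(R,\eta)>0$ when $|y|,|y'|\le R$ and $|y-y'|\ge\eta$, uniformly in $\varepsilon\in[0,1]$. Hence $w^\sigma-w\to0$ in measure as $\sigma\to0$, uniformly in $k$. The $L^{2+\iota}$ bound upgrades this to $L^2$.

Spatial translations are controlled by (3.4). The Kolmogorov–Riesz theorem gives the first assertion. The remaining ones follow from (2.1), Vitali's theorem and Fatou's lemma. ∎

The next lemma plays the role of Phan's Poincaré inequality for solutions.

**Lemma 9.** *There is $\eta=\eta(n,m,\Lambda)\in(0,1)$ such that every $\lambda$-admissible box $Q$ with*
$$\langle|\nabla v|\rangle_{4Q}\le\eta\lambda,\qquad\langle|F|^2\rangle_{4Q}\le(\eta\lambda)^2\tag{3.5}$$
*has a subdivision into $\lambda$-admissible boxes.*

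*Proof.* Suppose there are counterexamples for $\eta=1/k$. Normalize them as in (3.3) and apply Lemma 8. Since $\nabla w_k$ and $F_k$ tend to zero in $L^1$, the limit satisfies $\nabla w=0$ and $\partial_tb_\varepsilon(w)=0$. So $w$ is a constant $c$, with $|c|\le2$ and $1+\varepsilon c\ge0$.

Fix an integer $N\ge8\cdot3^{|\gamma|}$. For the $k$th box put
$$H_k=\max\{1+\varepsilon_kc,\ \varepsilon_k/N\}\in[\tfrac1{3N},3],\qquad\rho'=\rho/N,\qquad h'=H_kh .$$
Then $h'\ge\lambda\rho'$. Since $\gamma>-1$, we have $H_k^\gamma N^{-2}\le3^{|\gamma|}/N\le1/8$. So we can cut time to obtain a subdivision satisfying (3.1) with height $h'$.

In normalized variables each $4P$ lies in $Q_2$, and its measure is bounded below independently of $k$. Moreover,
$$\frac{\mathcal E(P,h')}{(\lambda\rho)^2}=\Big\langle y_k^2+\Big(\frac{\varepsilon_k}{H_k}\Big)^{p-2}|y_k|^p\Big\rangle_{4P},$$
where
$$y_k=w_k-c-e_k,\qquad e_k=\Big(\frac1N-c-\frac1{\varepsilon_k}\Big)_+ .$$
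Here $e_k\to e\in[0,1/N]$, with $e=0$ if $\varepsilon=0$, and $\varepsilon_k/H_k\le N$.

The integrand is at most $C(1+\Phi_{\varepsilon_k}(w_k))$. By Vitali's theorem it converges in $L^1(Q_2)$ to a constant not exceeding $e^2+N^{p-2}e^p\le2N^{-2}$. Thus for large $k$ every $P$ satisfies $\mathcal E(P,h')\le4(\lambda\rho')^2$, a contradiction. ∎

**Lemma 10.** *Assume $(H_r)$. There is $C_*$ such that for every $\omega>0$ there is $\delta\in(0,\eta]$ with the following property. Suppose that $\operatorname{osc}A\le\delta$, that $Q$ is $\lambda$-admissible, and that $\langle|F|^2\rangle_{4Q}\le(\delta\lambda)^2$. Then some vector field $W$ satisfies*
$$\langle|W|^r\rangle_{2Q}\le(C_*\lambda)^r,\qquad\langle|\nabla v-W|^2\rangle_{2Q}\le\omega\lambda^2 .$$

*Proof. Step 1: a bound for frozen solutions.* Let $\varepsilon\in[0,1]$, and let $w$ satisfy (3.3) with $\tilde F=0$ and a frozen matrix $\Lambda^{-1}I\le\bar A\le2\Lambda I$. We claim that $\langle|\nabla w|^r\rangle_{Q_2}\le C_*^r$, uniformly in $\varepsilon$.

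For $\varepsilon=0$ this is the linear estimate quoted in (F3). For $\varepsilon>0$, the function $\bar v=1+\varepsilon w$ solves (2.2), with $\|\bar v\|_{L^p(Q_4)}\le C$ and $\|\bar v-1\|_{L^2(Q_4)}\le C\varepsilon$. By (F2) it has a uniform Hölder bound on $Q_3$.

Hence there is $\varepsilon_0>0$ such that $\frac12\le\bar v\le2$ on $Q_3$ whenever $\varepsilon\le\varepsilon_0$. In that case (F3) gives $|\nabla\bar v|\le C\varepsilon$ on $Q_2$. If $\varepsilon>\varepsilon_0$, then $(H_r)$ gives $\|\nabla w\|_{L^r(Q_2)}\le C/\varepsilon_0$. This proves the claim.

*Step 2: passing to the limit.* Suppose the lemma fails for some $\omega$ and a sequence $\delta_k\to0$. Normalize and apply Lemma 8. We have $F_k\to0$ in $L^2$. There are frozen matrices $\bar A_k$ with $A_k-\bar A_k\to0$ in $L^1$, hence in $L^2$. We may assume that $\bar A_k\to\bar A$ weakly-$*$ in $L^\infty$; then so does $A_k$.

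Since $\bar A_k$ does not depend on $x$, we have $\bar A_k\nabla w_k=\operatorname{div}(w_k\bar A_k)\to\bar A\nabla w$ in distributions. Thus $A_k\nabla w_k\rightharpoonup\bar A\nabla w$ in $L^2_{\rm loc}$, and $w$ is as in Step 1.

For $0\le\zeta\in C_c^\infty(Q_4)$, (F1) gives
$$\iint\zeta A_k\nabla w_k\cdot\nabla w_k=\iint\Big[\Psi_{\varepsilon_k}(w_k)\zeta_t-w_k(A_k\nabla w_k+F_k)\cdot\nabla\zeta-\zeta F_k\cdot\nabla w_k\Big].$$
By Lemma 8 and (F1) for $w$, the right side tends to $\iint\zeta\bar A\nabla w\cdot\nabla w$. Expanding the square, we get
$$\iint\zeta A_k\nabla(w_k-w)\cdot\nabla(w_k-w)\to0 .$$
So $\nabla w_k\to\nabla w$ in $L^2(Q_2)$. For large $k$ the field $W=\lambda\nabla w$, written in the original variables, has both required properties. This is a contradiction. ∎

### 3.3 Proof of Proposition 5

We may assume that the right side of (1.2) is finite. Put
$$\lambda_0=\big(C_1(1+\langle v^p\rangle_{Q_4})\big)^{1/\kappa},\qquad\lambda_j=L^j\lambda_0 .$$

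**The tree.** By Lemma 6, subdivide $Q_1$ into $\lambda_0$-admissible boxes, and give them *level* $0$. Inductively, a box of level $j$ is $\lambda_j$-admissible, and we subdivide it as follows.

- If (3.5) holds with $\lambda=\lambda_j$, call the box *good*. Use Lemma 9 and give its children level $j$.
- Otherwise call it *bad*. Use Lemma 7 and give its children level $j+1$.

Almost every $z\in Q_1$ lies in exactly one box of each generation. Along this branch the diameters tend to zero and the level does not decrease. Let $E_j$ be the union of the boxes of level $j$. Up to null sets, $Q_1=E_0\supset E_1\supset\cdots$, and $E_j$ is the disjoint union of the maximal boxes of level $j$.

Let $\mathcal M$ be the uncentred maximal operator over all boxes. By [JMZ], it is bounded on $L^a$ for every $a>1$, and boxes differentiate integrals of $L^a$ functions.

If $z\notin E_{j+1}$, then all sufficiently small boxes on its branch are good and have level at most $j$. Hence
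$$|\nabla v|\le\lambda_j\quad\text{a.e. on }Q_1\setminus E_{j+1}.\tag{3.6}$$

**Decay of level sets.** Put $G=\mathcal M(|F|^2\mathbf 1_{Q_4})^{1/2}$. Fix an integer $l\ge2$, and take $\delta$ from Lemma 10 with $\omega=L^{-lr}$. We claim that
$$|E_{j+l}|\le C_2L^{-lr}|E_j|+|\{G>\delta\lambda_j\}|,\tag{3.7}$$
with $C_2$ independent of $j$ and $l$.

Let $Q$ be a maximal box of level $j$, and suppose that
$$S=Q\cap E_{j+l}\cap\{G\le\delta\lambda_j\}$$
is nonempty. Then $\langle|F|^2\rangle_{4Q}\le(\delta\lambda_j)^2$, so Lemma 10 provides a field $W$.

The branch of any $z\in S$ contains a bad box $P$ of level $j+l-1$. Since $l\ge2$, it is a strict descendant of $Q$, so $4P\subset2Q$. As $G(z)\le\eta\lambda_j$, it is the first condition in (3.5) that fails for $P$. Therefore
$$\mathcal M(|W|\mathbf 1_{2Q})(z)+\mathcal M(|\nabla v-W|\mathbf 1_{2Q})(z)>\eta L^{l-1}\lambda_j .$$
The $L^r$ and $L^2$ bounds for $\mathcal M$ give $|S|\le C(L^{-lr}+\omega)|Q|$. Summing over $Q$ proves (3.7).

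**Summation.** Since $s<r$, we can choose $l$ with $C_2L^{l(s-r)}\le\frac12$. This fixes $\delta$. By (3.7), the finite sums $\Sigma_J=\sum_{j\le J}\lambda_j^s|E_j|$ satisfy
$$\Sigma_J\le C\lambda_0^s+\tfrac12\Sigma_J+C\sum_j\lambda_j^s|\{G>\delta\lambda_j\}|\le C\lambda_0^s+\tfrac12\Sigma_J+C\|G\|_{L^s}^s .$$
Since $s>2$, we have $\|G\|_{L^s}\le C\|F\|_{L^s(Q_4)}$. Thus $\Sigma_J$ is bounded, and in particular $|E_j|\to0$. By (3.6),
$$\int_{Q_1}|\nabla v|^s\le\sum_j\lambda_j^s|E_j|\le C\lambda_0^s+C\int_{Q_4}|F|^s .\qquad∎$$

It remains to verify $(H_r)$. For full freezing, a linear change of variables, scaling and covering reduce this to $\bar A=I$, $M=1$, $Q=Q_2$ and $Q'=Q_1$.

## 4. Fast diffusion

Let $m_s<m<1$, so that $\gamma>0$. Let $\mathcal S$ be the set of continuous weak solutions $0\le v\le1$ of $\partial_tv^q=\Delta v$ in $K_1\times(-1,0]$. By (F2) and the energy estimate, $\mathcal S$ is compact under locally uniform convergence in $K_1\times(-1,0]$.

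The main step is to localize the Berryman–Holland extinction estimate, with an arbitrarily small loss in the exponent.

**Lemma 11.** *Let $0<b<1/\gamma$. If $v\in\mathcal S$ and $v(0,0)=0$, then*
$$v(x,t)\le C(n,m,b)|t|^b\quad\text{in }K_{1/4}\times(-\tfrac14,0].$$

*Proof.* By (F4), $v(\cdot,0)\equiv0$.

*Step 1: an inequality on time slices.* Let $\phi\in C_c^\infty(K_{3/4})$ with $0\le\phi\le1$. We claim that for a.e. $t\in(-1,0)$,
$$\int(v\phi)^{q+1}dx\le\frac\gamma q\,|t|\int|\nabla(v\phi)|^2dx.\tag{4.1}$$

Choose a smooth domain with $K_{3/4}\subset\Omega\Subset K_1$. Let $z$ be the solution from (F5) starting at time $t$ from $v(\cdot,t)\phi$, which we may assume is nonzero. Since $z\le v$, it vanishes by time $0$. While $H>0$,
$$\big(H^{\gamma/(q+1)}\big)'=-\frac\gamma q\,\frac D{H^{2/(q+1)}}\ge-\frac\gamma q\,\frac{D(t)}{H(t)^{2/(q+1)}} .$$
Integrating up to the extinction time gives $H(t)\le\frac\gamma q|t|D(t)$. This is (4.1).

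*Step 2: summing over cutoffs.* Put $a_*=(q+1)/\gamma$ and fix $0<a<a_*$. Choose cutoffs $\phi_0,\phi_1,\dots$ as in Step 1 with
$$\phi_0=1\text{ on }K_{1/2},\qquad\phi_{j+1}=1\text{ on }\operatorname{supp}\phi_j,\qquad|\nabla\phi_j|\le C(j+1)^2 .$$
Set $H_j(t)=\int v^{q+1}\phi_j^2\,dx$ and $H_{-1}=0$. By (F1),
$$\frac q{q+1}H_j'=-\int|\nabla(v\phi_j)|^2+\int v^2|\nabla\phi_j|^2 .$$

For the first term use (4.1) and $\int(v\phi_j)^{q+1}\ge H_{j-1}$. For the second use Young's inequality in the form
$$Bv^2\le\epsilon|t|^{-1}v^{q+1}+C_\epsilon B^{a_*}|t|^{a_*-1}.$$
This gives
$$H_j'\le-\frac{a_*}{|t|}H_{j-1}+\frac\epsilon{|t|}H_{j+1}+C_\epsilon(j+1)^{4a_*}|t|^{a_*-1}.$$

Choose $\vartheta\in(a/a_*,1)$ and $\epsilon=\vartheta(a_*\vartheta-a)$. Since $H_j\le2^n$, the series $Y=\sum_j\vartheta^jH_j$ converges uniformly. In distributions,
$$Y'\le-\frac{a_*\vartheta-\epsilon/\vartheta}{|t|}Y+C|t|^{a_*-1}=-\frac a{|t|}Y+C|t|^{a_*-1}.$$
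Thus $(|t|^{-a}Y)'\le C|t|^{a_*-a-1}$, which is integrable near $0$. Integrating from $-\frac12$, we get
$$\int_{K_{1/2}}v^{q+1}(x,t)\,dx\le C|t|^a\qquad(-\tfrac12\le t\le0).$$

*Step 3: the pointwise bound.* By (2.3) with $\rho=\frac12$ and $\tau\le\frac12$,
$$\sup_{K_{1/4}\times(-\tau/2,0]}v\le C\tau^{(2a-n)/\mu}+C\tau^{1/\gamma}.$$
Since $(2a_*-n)/\mu=1/\gamma$, the lemma follows on taking $a$ close to $a_*$. ∎

**Proof of Theorem 3.** Fix $k\ge1$. Choose $b<1/\gamma$ with $b(2+\gamma k)>k$. By Lemma 11 there is $\sigma\in(0,\frac14)$ such that the rescaling
$$\mathcal Tv(x,t)=\sigma^{-k}v(\sigma x,\sigma^{2+\gamma k}t)$$
satisfies $\mathcal Tv\le\frac12$ in $K_1\times(-1,0]$ whenever $v\in\mathcal S$ and $v(0,0)=0$. This rescaling preserves the equation. By compactness of $\mathcal S$, there is $\eta_0>0$ such that
$$v\in\mathcal S,\quad v(0,0)<\eta_0\quad\Longrightarrow\quad\mathcal Tv\in\mathcal S .$$

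If instead $v\in\mathcal S$ and $v(0,0)\ge\eta_0$, then (F2) gives $v\ge\eta_0/2$ in a backward cylinder of fixed size. There $v$ is smooth, and (F3) gives $|\nabla v(0,0)|\le C$.

Now let $v\in\mathcal S$ with $v(0,0)>0$. Let $j\ge0$ be the first index with $\sigma^{-kj}v(0,0)\ge\eta_0$. Then $\mathcal T^jv\in\mathcal S$, and
$$|\nabla v(0,0)|=\sigma^{j(k-1)}|\nabla\mathcal T^jv(0,0)|\le Cv(0,0)^{1-1/k}.$$

By translation, a solution as in Theorem 3 satisfies $|\nabla v^{1/k}|\le C$ on $Q_1\cap\{v>0\}$. By continuity, $v^{1/k}=u^{m/k}$ is Lipschitz in $x$ on all of $Q_1$. Since $k$ is arbitrary and $u\le1$, the theorem follows. ∎

**Proof of Theorem 1.** Theorem 3 with $\theta=m$ gives $(H_r)$ for full freezing and every $r$.

Let $m_c<m<1$, and let $0\le v\le1$ solve (2.2) in $Q_2$. Near a point of $Q_1$ where $v=v_0>0$, divide $v$ by $v_0$ and rescale time by $v_0^\gamma$. The Harnack inequality in (F4), followed by (F3), gives $|\nabla v|\le Cv_0\le C$ near that point. Also $\nabla v=0$ a.e. on $\{v=0\}$. So $(H_r)$ holds for partial freezing and every $r$.

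In both cases Proposition 5 applies. ∎

## 5. Slow diffusion

We verify $(H_{k+2})$, for suitable $k>2$, by an integral form of the Bernstein–Bénilan method.

**Lemma 12.** *Let $\ell=m-1>0$ and $k>2$. Assume one of the following:*

- *(a) $\ell(k+1)(k-2)^2<2k^2$;*
- *(b) $(n-1)\ell^2\le1$, and $k$ is sufficiently large in terms of $n$ and $m$.*

*Then every solution $0\le u\le1$ of $u_t=\Delta u^m$ in $Q_2$ satisfies $\|\nabla u^m\|_{L^{k+2}(Q_1)}\le C(n,m,k)$.*

*Proof.* By (F6) and lower semicontinuity, it suffices to treat smooth solutions with $0<u\le2$.

*Step 1: a pointwise identity.* Let $a,\beta\in(0,1)$ be parameters. Put
$$\theta=m-\beta>\ell,\qquad f=u^\theta,\qquad g=\frac{|\nabla f|^2}{\theta f},\qquad\omega=u^\ell|\nabla f|^{k-2}.$$
Then $g=\nabla\log u\cdot\nabla f$ and $f_t=mu^\ell(\Delta f+\beta g)$.

Suppose first that $n\ge2$. Where $\nabla f\neq0$, decompose $D^2f$ with respect to $\nu=\nabla f/|\nabla f|$. Let $N=D^2f\,\nu\cdot\nu$, and let $Z$ be the component of $D^2f\,\nu$ orthogonal to $\nu$. Let $T$ and $S$ be the trace and the trace-free part of the block on $\nu^\perp$. Thus
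$$\Delta f=N+T,\qquad|D^2f|^2=N^2+2|Z|^2+|S|^2+\frac{T^2}{n-1}.$$

The fields
$$X_0=\omega(\Delta f+\beta g)\nabla f,\qquad X_1=\omega g\nabla f,\qquad X_2=\omega(D^2f\,\nabla f-\Delta f\,\nabla f)$$
are $C^1$, because $k>2$. Direct differentiation gives
$$\begin{aligned}
\operatorname{div}X_0&=\tfrac1{km}\partial_t|\nabla f|^k+\omega\,(T+(k-1)N)(T+N+\beta g),\\
\operatorname{div}X_1&=\omega g\,\big(T+(k+1)N-(1-\beta)g\big),\\
\operatorname{div}X_2&=\omega\big(k|Z|^2+|S|^2-\tfrac{n-2}{n-1}T^2-kNT-\ell gT\big).
\end{aligned}$$
All terms vanish where $\nabla f=0$. With $X=X_0-\frac{k-1}{k+1}\beta X_1+aX_2$, the terms in $gN$ cancel, and
$$\tfrac1{km}\partial_t|\nabla f|^k+\omega\mathcal D=\operatorname{div}X.\tag{5.1}$$
Here
$$\begin{aligned}
\mathcal D={}&a(k|Z|^2+|S|^2)+(k-1)\Big(N+\frac{k(1-a)}{2(k-1)}T\Big)^2\\
&+\Gamma T^2+\Big(\frac{2\beta}{k+1}-a\ell\Big)gT+\frac{k-1}{k+1}\beta(1-\beta)g^2,
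\end{aligned}$$
with
$$\Gamma=1-a\,\frac{n-2}{n-1}-\frac{k^2(1-a)^2}{4(k-1)} .$$
Therefore $\mathcal D\ge c(|D^2f|^2+g^2)$ for some $c>0$, provided that
$$\Big(\frac{2\beta}{k+1}-a\ell\Big)^2<4\,\frac{k-1}{k+1}\,\beta(1-\beta)\,\Gamma.\tag{5.2}$$

If $n=1$, the terms $T,Z,S$ are absent, and the lower bound on $\mathcal D$ holds for every $k>2$.

*Step 2: choice of parameters.* In case (a), choose $a$ slightly larger than $(k-2)^2/k^2$, and put $\beta=(k+1)a\ell/2<1$. The left side of (5.2) is zero, and
$$\Gamma\ge(1-a)\Big(1-\frac{k^2(1-a)}{4(k-1)}\Big)>0 .$$

In case (b), put $j=1/(k+1)$, $\beta=\frac12$ and $a=1-j$. Then (5.2) reads
$$\big(\ell-(1+\ell)j\big)^2<(1-2j)\Big(\frac1{n-1}+\Big(\frac{n-2}{n-1}-\frac14\Big)j+O(j^2)\Big).$$
If $(n-1)\ell^2<1$, this holds for small $j$. If $(n-1)\ell^2=1$, the right side minus the left side equals $(\frac34+2\ell-\ell^2)j+O(j^2)$. This is positive for small $j$, since $\ell\le1$.

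*Step 3: integration.* Let $\zeta\in C_c^\infty(Q_2)$, with $0\le\zeta\le1$ and $\zeta=1$ on $Q_1$. Test (5.1) with $\zeta^{k+2}$. Since $|X|\le C\omega|\nabla f|(|D^2f|+g)$ and $u\le2$, Young's inequality gives
$$\iint\omega g^2\zeta^{k+2}\le C\iint|\nabla f|^k\zeta^k .$$
Now $\omega g^2=\theta^{-2}u^{\ell-2\theta}|\nabla f|^{k+2}\ge c|\nabla f|^{k+2}$, because $\ell<2\theta$. Hölder's inequality then yields $\iint(|\nabla f|\zeta)^{k+2}\le C$. Finally,
$$|\nabla u^m|=\frac m\theta u^\beta|\nabla f|\le C|\nabla f|.\qquad∎$$

**Proof of Theorem 2.** With $r=k+2$, condition (a) says exactly that $4<r<s_m$. Condition (b) gives arbitrarily large $r$. In either case of the theorem, $(H_r)$ holds for some $r>s$, and Proposition 5 applies. ∎

## 6. Proof of Theorem 4

**Part 1.** For $m<m_s$, consider the classical singular solution
$$v=\big(c(5-t)|x|^{-2}\big)^{1/\gamma},\qquad c=\tfrac2q\big(n-2-\tfrac2\gamma\big).$$
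Since $2+4/\gamma<n$, it is a weak solution in $Q_4$, including across $x=0$. Its gradient is not in $L^s_{\rm loc}$ for $s\ge n\gamma/(q+1)$.

For $m=m_s$, let $U$ be an Aubin–Talenti solution of $-\Delta U=\frac q\gamma U^q$. The solutions
$$v_R=(5-t)^{1/\gamma}R^{(n-2)/2}U(Rx)$$
are bounded in $L^{q+1}(Q_4)$. For every $s>2$, however, $\|\nabla v_R\|_{L^s(Q_1)}\to\infty$ as $R\to\infty$.

**A scaling remark.** Let $n=2$ and $0<\alpha<1$. Suppose that, for $t<0$, we have $\nabla v\not\equiv0$ and
$$v(\sigma x,\sigma^{2+\gamma\alpha}t)=\sigma^\alpha v(x,t)\qquad(\sigma>0).\tag{6.1}$$
The integral $I(\sigma)$ of $|\nabla v|^s$ over $K_\sigma\times(-\sigma^{2+\gamma\alpha},0)$ equals $\sigma^{4+\gamma\alpha-s(1-\alpha)}I(1)$, and $I(1)>0$. If it is finite, it must tend to zero with $\sigma$. Hence
$$\nabla v\notin L^s\text{ near }(0,0)\quad\text{for }s\ge\frac{4+\gamma\alpha}{1-\alpha}.\tag{6.2}$$

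**Part 2.** For $n=2$ and $m>1$, the focusing solution of Aronson and Graveleau [AG] has $u^{m-1}(x,0)=c|x|^{\epsilon_m}$. It satisfies (6.1) with $\alpha=\epsilon_mm/(m-1)$, and it continues past $t=0$. By [AGV], $\epsilon_m\to0$ as $m\to\infty$. So the threshold in (6.2) tends to $4$. For $n>2$, add dummy variables. Focusing was used in the same way for the Hele-Shaw limit in [DP].

**Part 3.** Let $n=2$ and $q>9e^{16}$. For $\alpha\in(0,1]$ solve
$$V''+\frac{V'}\xi=|V|^\gamma(\xi V'-\alpha V),\qquad V(0)=-1,\quad V'(0)=0 .$$
We will find $\alpha<1$ for which $V$ is global and grows like $\xi^\alpha$. A dot denotes $\xi\,d/d\xi$. Put $J=\dot V$ and $X=\xi^2|V|^\gamma$, so that
$$\dot J=X(J-\alpha V).$$
The solution continues as long as $V$ stays bounded.

*The region $V<0$.* Here $J$ is positive and increasing, so $V$ has a first zero $\xi_0$. On $[0,\xi_0]$ put $M(\xi)=\int_0^\xi y|V(y)|^qdy$ and $Y=\dot M=\xi^2|V|^q$. Integration gives
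$$\alpha M\le J=\big(\tfrac2q+\alpha\big)M-\tfrac1qY\le2M\le\xi^2 .$$
Hence $V\le-1+\xi^2/2$ and $\xi_0>1$. Also $|V|^q\ge\frac12$ on $[0,q^{-1/2}]$. Consequently
$$M(q^{-1/2})\ge\frac1{4q},\qquad J(\xi_0)\ge c_0:=\frac1{2q^2}.\tag{6.3}$$

*Shooting.* For $\xi>\xi_0$ put $P=J/V$, which starts from $+\infty$. We follow the solution while $P>\alpha$. There $J$ increases, and
$$\dot P=X(P-\alpha)-P^2,\qquad\dot X=X(2+\gamma P).$$
Let $\mathcal U$ be the set of $\alpha$ for which $P$ reaches $\alpha$. Let $\mathcal O$ be the set of $\alpha$ for which $\dot P>0$ at some point while $P>\alpha$.

Both sets are open in $(0,1]$, since $\dot P=-\alpha^2$ when $P=\alpha$. They are disjoint: at a zero of $\dot P$ we have $\ddot P=\dot X(P-\alpha)>0$, so $\dot P$ stays positive once it is positive.

*Small $\alpha$ are not in $\mathcal U$.* Otherwise, at the first point where $P=2\alpha$ we would have $\dot P\le0$, that is, $X\le4\alpha$. But at that point $V=J/(2\alpha)\ge c_0/(2\alpha)$ and $\xi>1$. So $X\ge(c_0/2\alpha)^\gamma$, which is a contradiction for small $\alpha$.

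*The value $\alpha=1$ is in $\mathcal U$.* On $(0,\xi_0)$ we have
$$\dot Y=Y(2-qJ/|V|)\le\dot M(2-qM).$$
Hence $0\le Y\le2M-qM^2/2$. This gives $M\le4/q$ and $J(\xi_0)\le8/q$.

Suppose $1\notin\mathcal U$. Then $J>V$ throughout, and $J\ge1/(4q)$ for $\xi\ge q^{-1/2}$ by (6.3). So $V$ reaches $e^{-16}$ at some $\xi\le e^{8q}$. While $0\le V\le e^{-16}$, we have $dJ/dV\le X\le e^{16q}V^{q-1}$. Therefore $J\le9/q<V$ when $V=e^{-16}$, a contradiction.

*Conclusion.* By connectedness, some $\alpha\in(0,1)$ lies in neither set. For this $\alpha$ we have $P>\alpha$ and $\dot P\le0$, so $V$ is global. For large $\xi$,
$$0<P-\alpha\le P^2/X\le C\xi^{-2}.$$
Thus $V/\xi^\alpha$ has a finite positive limit, and $|V'|\le C\xi^{\alpha-1}$.

Put $b=1/(2+\gamma\alpha)$ and
$$v(x,t)=(-t)^{\alpha b}\,V\big(\sqrt{qb}\,|x|(-t)^{-b}\big).$$
This function solves $\partial_t(|v|^\gamma v)=\Delta v$ for $t<0$ and satisfies (6.1). It is locally bounded up to $t=0$, where it tends to $c|x|^\alpha$. Moreover $|\nabla v|\le C|x|^{\alpha-1}\in L^2_{\rm loc}$.

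Continue $v$ past $t=0$ in a ball by solving the Cauchy–Dirichlet problem with initial value $c|x|^\alpha$. We obtain a bounded sign-changing weak solution for which (6.2) holds at an interior point. ∎
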